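# Asymptotic completeness for three quasi-particles in weakly coupled quantum lattice systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yarotsky constructed quasi-particles and isometric wave operators for weak perturbations of non-interacting gapped lattice systems. We prove asymptotic completeness in the two-particle band in every dimension, and in the three-particle band in dimensions $d\ge2$. Bound-state channels are included, and nothing is assumed about two-body eigenvalues or threshold resonances. The three-particle result assumes that the group velocity is a finite-to-one function of momentum. It applies to the Ising model in a strong transverse field and to three magnons in the Heisenberg ferromagnet.

## 1. Introduction

### 1.1 The model and earlier work

Consider a translation invariant Hamiltonian $\sum_x h_x+\sum_x\phi_x$ on $\mathbb Z^d$. The single-site operator $h\ge0$ may be unbounded and has a simple, isolated eigenvalue $0$. The perturbation $\phi$ is bounded and has a fixed finite range. Let $\Sigma$ be the set of finite sums of points of $\operatorname{spec}h$. For small $\|\phi\|$, Theorems 1–4 of [Y] state the following.

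* The finite-volume ground states are simple. With $E_\Lambda$ the ground state energy, $\operatorname{spec}(H_\Lambda-E_\Lambda)\subset\bigcup_{a\in\Sigma}[a-c\|\phi\|a,\,a+c\|\phi\|a]$.
* The ground states converge. In the GNS representation of the limit, $H_\Lambda-E_\Lambda$ has a self-adjoint weak resolvent limit $\mathbf H$, which obeys the same spectral bound.
* A simple eigenvalue $\mu>0$ of $h$ that is isolated in $\Sigma$, and is not a sum of several nonzero spectral values, produces a one-particle subspace $\mathcal H_1$. Its dispersion relation $m$ is real analytic on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$.

The scattering theorem [Y, Theorem 5] gives, for non-constant $m$, isometric wave operators on the Fock space over $\mathcal H_1$. It does not determine their ranges. Bachmann, Dybalski and Naaijkens [BDN] extended the existence result to general gapped spin systems with an isolated mass shell.

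Completeness is known for two magnons in the Heisenberg model (Graf and Schenker [GS]) and for two particles in certain Euclidean lattice field theories (Auil and Barata [AB]). Dybalski [D] constructed many-particle asymptotic observables. He noted that asymptotic completeness for lattice systems "appears to be an open problem beyond the two body scattering". Apart from exactly solvable chains, the multichannel three-body results with non-quadratic dispersion that I know concern particular continuum models [GL, BS].

### 1.2 Results

For $N=2$ or $3$ we use the following version of Yarotsky's spectral assumption.

**(S$_N$)** For some $1\le\ell\le N$, the numbers $\mu,\dots,\ell\mu$ are simple eigenvalues of $h$. For $1\le n\le N$, the point $n\mu$ is isolated in $\Sigma$, and its representations as sums of nonzero spectral values of $h$ use only $\mu,\dots,\ell\mu$.

This holds for every two-level system and every spin in a magnetic field. Let $\mathcal H_n$ be the spectral subspace of $\mathbf H$ for the band near $n\mu$. Its *bound-state subspace* $\mathcal B_n$ is the direct integral, over total momentum, of the pure point subspaces of the fibres.

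Section 7 constructs commuting, almost local operators $a_x^*$ such that the vectors $a_x^*\Omega$ form an orthonormal basis of $\mathcal H_1$. Here $\Omega$ is the ground state. Define $J_n$ on $\ell^2((\mathbb Z^d)^n)$ by
$$J_n\delta_{x_1,\dots,x_n}=(n!)^{-1/2}a^*_{x_1}\cdots a^*_{x_n}\Omega .$$
The wave operators are the strong limits
$$W_n^\pm=\lim_{t\to\pm\infty}e^{it\mathbf H}J_ne^{-it(m(p_1)+\dots+m(p_n))}\quad\text{on symmetric functions},$$
$$W_{21}^\pm=\sqrt3\lim_{t\to\pm\infty}e^{it\mathbf H}J_3\,(J_2^*e^{-it\mathbf H}\otimes J_1^*e^{-it\mathbf H})\quad\text{on }\mathcal B_2\otimes\mathcal H_1 .$$
We will check that the $W_n^\pm$ are Yarotsky's operators.

**Theorem 1.** Let $\|\phi\|$ be small enough, depending on $h$ and the range of $\phi$.

**(a)** Assume (S$_2$), $d\ge1$, and that $m$ is non-constant. Then $\mathcal H_2=\mathcal B_2\oplus\operatorname{Ran}W_2^\pm$.

**(b)** Assume (S$_3$), $d\ge2$, and that $\nabla m:\mathbb T^d\to\mathbb R^d$ is finite-to-one. Then $W_{21}^\pm$ exist and are isometric, and
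$$\mathcal H_3=\mathcal B_3\oplus\operatorname{Ran}W_{21}^\pm\oplus\operatorname{Ran}W_3^\pm .$$

In both cases almost every fibre has no singular continuous spectrum, and the scattering operator of the band is unitary.

**(c)** Replace $\phi$ by $\lambda\phi$. Suppose the first-order term of $m$ in $\lambda$ is $\mathrm{const}+\sum_jt_j\cos p_j$ with all $t_j\ne0$. Then $\nabla m$ is finite-to-one for all small $\lambda\ne0$.

Part (b) is the main new result. Two examples, both for $d\ge2$:

* **Transverse-field Ising model.** Take $h=(1-\sigma^z)/2$ and $\phi=-\lambda\sum_j\sigma_0^x\sigma^x_{e_j}$. Then $t_j=-2$. For small $\lambda\neq0$, asymptotic completeness holds at all energies below the four-particle band.
* **Heisenberg ferromagnet of any spin.** The magnetic field is constant on each magnon sector, so $\lambda$ only rescales time. Three-magnon scattering is therefore complete with no smallness condition.

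Part (b) rests on a three-body theorem with no small parameter. Call an operator on $\ell^2((\mathbb Z^d)^n)$ *short-range* if it commutes with simultaneous translations and its kernel decays faster than every power of the diameter of its $2n$ arguments. On $\ell^2((\mathbb Z^d)^3)$ let
$$H_0=\sum_{i=1}^3m(p_i),\qquad H_\alpha=H_0+V_\alpha,\qquad H=H_0+\sum_\alpha V_\alpha+V_{123}.\tag{1}$$
Here $\alpha$ runs over the three pairs, $V_\alpha$ is a self-adjoint short-range two-body operator acting on the pair $\alpha$, and $V_{123}$ is self-adjoint and short-range. The index $a$ stands for $0$ or a pair. Let $\mathcal B_\alpha$ be the bound-state subspace of the pair $\alpha$, tensored with the space of the third particle.

**Theorem 2.** Let $d\ge2$, let $m$ be real analytic, and let $\nabla m$ be finite-to-one. For almost every total momentum $P$, the strong limits $\mathcal W_a^\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_a}$ exist in the fibre, and
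$$\mathcal H_{\rm cont}(H(P))=\mathcal H_{\rm ac}(H(P))=\operatorname{Ran}\mathcal W_0^\pm\oplus\bigoplus_\alpha\mathcal W_\alpha^\pm\mathcal B_\alpha .$$

The proof does not use a Mourre estimate for $H$. Its main step, Lemma 6, says that a wave scattered by one pair is unlikely to be scattered by another pair when the three particles are not all close together. We combine this with Mourre estimates for the $H_\alpha$ and the method of Enss [E]. We make no claim about four or more particles, or about three particles when $d=1$.

## 2. Preliminaries

**Lemma 1.** Let $m$ be analytic and non-constant, and let $H^{(2)}=m(p_1)+m(p_2)+V$ with $V$ self-adjoint and short-range. For almost every total momentum $K$, the free fibre is absolutely continuous, and the wave operators exist and have range $\mathcal H_{\rm cont}(H^{(2)}(K))$.

*Proof.* The fibre is $e+V(K)$ on $L^2(\mathbb T^d)$, where $e(k)=m(k)+m(K-k)$. The kernel of $V(K)$ is smooth in all variables, including $K$, so $V(K)$ is trace class. The Fourier coefficients of $e$ are $\hat m(x)+\hat m(-x)e^{-iKx}$, so $e$ is non-constant for almost every $K$. Multiplication by $e$ is then absolutely continuous. The Kato–Rosenblum theorem gives wave operators onto $\mathcal H_{\rm ac}$.

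For a smooth real vector field $Z$ put $A(Z)=i(Z+\frac12\operatorname{div}Z)$. With $Z=\nabla e\cdot\nabla$, we have $i[H^{(2)}(K),A(Z)]=|\nabla e|^2+\text{compact}$, and all higher commutators are bounded. Mourre's theorem [M] excludes singular continuous spectrum away from the finitely many critical values of $e$, hence everywhere. ∎

From here through Section 6 we assume the hypotheses of Theorem 2.

### Notation

The fibre at $P$ is $L^2(\mathbb M)$, where $\mathbb M=\{p_1+p_2+p_3=P\}\cong\mathbb T^{2d}$. We usually suppress $P$. The operator $H_0$ is multiplication by $\Phi=\sum m(p_i)$, and we call the level sets of $\Phi$ *shells*. Put $v_i=\nabla m(p_i)$.

The Fourier dual variable $X$ is a configuration modulo translations. Let $y_\alpha$ be the relative position within the pair $\alpha$, and set
$$|X|^2=\sum_\alpha|y_\alpha|^2,\quad F_r=1(|X|\ge r),\quad U(t)=e^{-itH},\quad U_a(t)=e^{-itH_a},\quad D_\alpha=U_\alpha-U_0 .$$
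The *$\alpha$-coordinates* on $\mathbb M$ are $(q,k)$, where $q$ is the momentum of the particle outside $\alpha$ and $k$ is that of one member of $\alpha$. The dual variables are $(x,y)$, with $y=y_\alpha$. At fixed $q$, the operator $V_\alpha$ acts as $V(P-q)$.

### Locality

**Lemma 2.** There is $c_0>0$ such that, for $|\tau|\le c_0r$, each of $U(\tau)$ and $U_a(\tau)$ has norm $O(r^{-\infty})$ between sets of configurations at distance at least $r/100$. For such $\tau$, for $f\in C_c^\infty(\mathbb R)$ and for $\alpha\ne\beta$, the following hold up to $O(r^{-\infty})$:
$$U(\tau)F_r=\Big(U_0(\tau)+\sum_\alpha D_\alpha(\tau)\Big)F_r,\tag{2}$$
$$f(H)F_r=\Big(f(H_0)+\sum_\alpha\big(f(H_\alpha)-f(H_0)\big)\Big)F_r,\tag{3}$$
$$F_rD_\beta(\tau)\big(f(H_\alpha)-f(H_0)\big)=0.\tag{4}$$

*Proof.* Truncate the matrix of the Hamiltonian at range $\sqrt r$, at a cost $O(r^{-\infty})$. Conjugation by $\exp(\operatorname{dist}(X,S)/\sqrt r)$ changes the truncated operator by $O(r^{-1/2})$, uniformly in the set $S$. The truncated evolution between the two sets is therefore bounded by $\exp((C|\tau|-r/100)/\sqrt r)$. This proves the first claim.

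Split $\{|X|\ge r\}$ according to which $|y_\alpha|$ is smallest. The other two relative distances are then at least $r/3$. On that piece, Duhamel's formula shows that $U-U_\alpha$ and $D_\beta$, for $\beta\ne\alpha$, are negligible. This gives (2), and Fourier transformation in time gives (3).

In the same way, the range of $f(H_\alpha)-f(H_0)$ is negligible outside $\{|y_\alpha|<r/10\}$. The operator $F_rD_\beta(\tau)$ is negligible on vectors supported outside $\{|y_\beta|<r/10,\ |X|>r/2\}$. These two sets are disjoint, which gives (4). ∎

### Collision vector fields

In $\alpha$-coordinates, let $\mathcal X_\alpha$ be the family
$$(\partial_{k_i}\Phi)\partial_{k_j}-(\partial_{k_j}\Phi)\partial_{k_i},\qquad i<j .$$
These fields are analytic and divergence-free, and they annihilate $\Phi$. They generate unitary groups commuting with $H_0$. Where $\nabla_k\Phi\ne0$, they span its orthogonal complement in $k$-space. Put
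$$\|u\|_\alpha=\|u\|+\sum_{L\in\mathcal X_\alpha}\|Lu\|.$$

For $L\in\mathcal X_\alpha$, every $L^nV_\alpha$ is bounded. Duhamel's formula gives $\|L^nD_\alpha(t)\|\le C_n|t|$. Interpolating with $\|D_\alpha\|\le2$, we obtain
$$\|LD_\alpha(t)\|\le C_\eta\langle t\rangle^\eta\quad\text{for every }\eta>0.\tag{5}$$
Note also that $D_\alpha(t)^*=D_\alpha(-t)$.

### Thin sets

A set of pairs $(P,E)\in\mathbb T^d\times\mathbb R$ is *thin* if it lies in countably many $C^1$ images of manifolds of dimension at most $d$. Apply Sard's theorem to the $P$-components of these maps. It shows that, for almost every $P$, a thin set contains only countably many points $(P,E)$.

We use a standard fact from analytic stratification. An analytic subset of an analytic manifold is a countable union of connected analytic submanifolds, on each of which a given analytic map has constant rank. It has two consequences.

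* The critical values of an analytic map lie in countably many analytic submanifolds of positive codimension.
* Since $\nabla m$ is finite-to-one, it is an immersion on each such piece of $\mathbb T^d$. Hence $\det\nabla^2m\not\equiv0$. Moreover, there are countably many smooth maps $\kappa_i$ from open subsets of $\mathbb R^d$ to $\mathbb T^d$ such that every $q$ equals $\kappa_i(\nabla m(q))$ for some $i$.

## 3. Geometry of the shells

**Lemma 3.** Let $(P,E)$ lie outside a certain thin set, with $E$ a regular value of $\Phi$. For all $\alpha\ne\beta$ and $p\in\Phi^{-1}(E)$, there are $L_1,\dots,L_n\in\mathcal X_\alpha\cup\mathcal X_\beta$ such that the composition of flows
$$s\mapsto\exp(s_1L_1)\cdots\exp(s_nL_n)\,p$$
has rank $2d-1$ at some $s\in\mathbb R^n$.

*Proof.* Take $\alpha=\{1,3\}$, $\beta=\{2,3\}$ and coordinates $(p_1,p_2)$. At a point of a regular shell, one of $v_1-v_3$ and $v_2-v_3$ is nonzero, say the first. Some field in $\mathcal X_\alpha$ then moves $p_3$ and fixes $p_2$. Since $\nabla m$ is finite-to-one, we obtain:

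(∗) The points with $v_1\ne v_3$ and $v_2\ne v_3$ are dense in every submanifold of a regular shell to which both families are tangent. This includes the shell itself.

Choose a composition of flows and a value of $s$ of maximal rank. The local image is an analytic manifold $O$ to which both families are tangent, since otherwise one more flow would increase the rank. Suppose that $\dim O\le2d-2$. We show that $(P,E)$ lies in a fixed thin set.

By (∗), after shrinking $O$ we have $TO=(v_1-v_3)^\perp\times(v_2-v_3)^\perp$. Thus locally $O=C_1\times C_2$, with hypersurfaces $C_i\subset\mathbb T^d$. For $b_i\in T_{p_i}C_i$ we have
$$b_i\cdot(v_i-v_3)=0,\qquad \nabla^2m(p_3)(b_1,b_2)=0.\tag{6}$$
The second identity is the derivative of the first along the other factor.

*Case 1: $T_{p_1}C_1=T_{p_2}C_2$ for all $p_1,p_2$.* All these spaces equal one hyperplane $T$, and $p_3$ ranges over an open piece of a translate of $T$. By (6) and analyticity, $m$ is affine on that whole translate. Being bounded, it is constant there. By (6), $m$ is also constant on the translates containing $C_1$ and $C_2$.

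For $d\ge3$ this is impossible, because $\nabla m$ would map a manifold of dimension at least two into a line. For $d=2$, the line $T$ must be rational, since $m$ is non-constant. In each rational direction, $m$ is constant on only finitely many closed lines. Otherwise a directional derivative would vanish identically, contradicting $\det\nabla^2m\not\equiv0$. So $E$ belongs to a fixed countable set.

*Case 2: the tangent spaces differ somewhere.* Then $p_3$ covers an open set. At a point where $\nabla^2m(p_3)$ is invertible, (6) forces $d-1\le1$, so $d=2$.

Let $L$ be the single field in $\mathcal X_\alpha$, and define an analytic function on $\mathbb T^2\times\mathbb T^2$ by
$$G(p_1,p_3)=\det(Lv_3,L^2v_3).$$
By (6), the flow of $L$ in $O$ moves $v_3$ along a straight line. Hence $G(p_1,p_3)=0$ on $O$, and symmetrically $G(p_2,p_3)=0$.

We claim that $G\not\equiv0$. Integration by parts gives $\int\det\nabla^2m=0$, so the Hessian is definite at some point $p_*$. For $p_1+p_3=2p_*$, the orbits of $L$ near $p_1=p_*$ are closed curves. On them $v_3$ traces a closed regular curve, whose curvature cannot vanish identically. This proves the claim.

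Fix a countable dense set of points $p_3$ with $G(\cdot,p_3)\not\equiv0$. Some point of $O$ has $p_3$ in this set. For each such $p_3$, the solutions of $G(p_1,p_3)=G(p_2,p_3)=0$ form an analytic set of dimension at most $2=d$. The resulting pairs $(P,E)$ form a thin set. ∎

## 4. Mourre estimates across two-body thresholds

Building conjugate operators from a stratification is an idea of Gérard and Nier [GN]. Our fibres have continuous spectrum and may have eigenvalues at thresholds. To handle these we use Atiyah's method of dividing by an analytic function [A].

For $s=(K,\mathcal E)\in\mathbb T^d\times\mathbb R$ put
$$e_s(k)=m(k)+m(K-k)-\mathcal E,\qquad T_s=e_s+V(K).$$
A dot denotes differentiation along a tangent vector $\dot s$. Call $\dot s$ *neutral* at $s$ if

1. $\dot e(k)=0$ whenever $e_s(k)=0$ and $\nabla_ke_s(k)=0$; and
2. $\langle\varphi,\dot T\varphi\rangle=0$ for all $\varphi\in\ker T_s$.

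**Lemma 4.** There is a countable family of $C^2$ submanifolds $\mathcal N\subset\mathbb T^d\times\mathbb R$ such that every $s$ lies on some $\mathcal N$ whose tangent vectors at $s$ are all neutral.

*Proof.* We prove this for the points of a connected analytic submanifold $S$, by induction on $\dim S$. Dimension zero is trivial. If $\dim S>0$, then $e\not\equiv0$ on $S\times\mathbb T^d$. Otherwise a nonzero tangent vector would give $\dot K\cdot\nabla m\equiv\dot{\mathcal E}$, which is impossible.

*Step 1: discarding lower-dimensional sets.* Pass to a countable open cover of $S$. Hironaka's theorem [Hi] gives a proper analytic map $\pi:M\to S\times\mathbb T^d$ which is an isomorphism over $\{e\ne0\}$. In each of countably many charts covering $M$, the function $e\circ\pi$ is a monomial times a nowhere vanishing function.

Consider the projections to $S$ from all coordinate subspaces of these charts, and from the hypersurface $\{e=0,\ de\ne0\}$. Their critical values lie in countably many analytic submanifolds of lower dimension, to which the induction hypothesis applies. Call the remaining points of $S$ *regular*.

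At a regular point, condition 1 holds for every tangent vector of $S$. Indeed, a violation would be a critical point of the last projection.

*Step 2: a regularized inverse of $e_s$.* For $\operatorname{Re}z>0$ let $\sigma_s(z)=\operatorname{sgn}(e_s)|e_s|^z$. Over a small neighbourhood $S'$ of a regular point, $M$ is covered by finitely many charts $(s,w)$ in which $e\circ\pi$ is a unit times a monomial $w^\nu$. The Jacobian of $\pi$ has constant sign on each orthant.

For a test function $g$, the integral $\int\sigma_s(z)g\,dk$ is thus a finite sum of terms
$$\int_{\text{orthant}}|w^\nu|^z\,b(s,w,z)\,g(k(s,w))\,dw,$$
where $b$ is smooth, compactly supported in $w$, and entire in $z$. Integration by parts in $w$ continues $\sigma(z)$ meromorphically to $\operatorname{Re}z>-2$. Its values lie in $C^2(S';\mathsf H^{-n})$ for some $n>d/2$, where $\mathsf H^n$ denotes the Sobolev space. Let $\sigma_s$ be the constant Laurent coefficient at $z=-1$. It is a real distribution.

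The operators $\mathcal M_s=1+V(K)\sigma_s$ form a $C^2$ family of Fredholm operators on $\mathsf H^n$. Let $S_j$ be the set where $\dim\ker\mathcal M_s=j$.

*Step 3: condition 2.* Let $s_0\in S_j$ be regular. Choose a $C^2$ submanifold $\mathcal N\subset S'$ of minimal dimension that contains a neighbourhood of $s_0$ in $S_j$. We claim that condition 2 holds on $T_{s_0}\mathcal N$.

Take $\varphi\in\ker T_{s_0}$. The function $g_0=e_{s_0}\varphi=-V\varphi$ is smooth. By Step 2, $e_{s_0}\not\equiv0$, so $e_{s_0}\neq0$ almost everywhere. For $\operatorname{Re}z>-1$, analytic continuation gives
$$\sigma_{s_0}(z)g_0=|e_{s_0}|^{z+1}\varphi,\qquad\int\dot\sigma(z)|g_0|^2=z\int\dot e\,|e_{s_0}|^{z+1}|\varphi|^2 .$$
Letting $z\downarrow-1$, we obtain
$$\sigma_{s_0}g_0=\varphi,\qquad\int\dot\sigma\,|g_0|^2=-\langle\varphi,\dot e\varphi\rangle .\tag{7}$$
In particular, $g_0\in\ker\mathcal M_{s_0}$.

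Let $Q$ be a projection onto $\operatorname{Ran}\mathcal M_{s_0}$. Near $s_0$, the spaces $\ker Q\mathcal M_s$ form a $C^2$ bundle of rank $j$, and on $S_j$ they equal $\ker\mathcal M_s$. Extend $g_0$ to a $C^2$ section $g(s)$ of this bundle. The real $C^2$ function
$$\Theta(s)=\langle\sigma_sg,\mathcal M_sg\rangle=\int\sigma_s|g|^2+\langle\sigma_sg,V\sigma_sg\rangle$$
vanishes on $S_j$ near $s_0$.

This is a Hermitian form in $g$, and at $s_0$ the vector $g_0$ lies in its kernel. Thus $\dot g$ does not contribute to $\dot\Theta(s_0)$. By (7) and $V\varphi=-g_0$,
$$\dot\Theta(s_0)=\int\dot\sigma|g_0|^2+2\operatorname{Re}\langle\dot\sigma g_0,V\varphi\rangle+\langle\varphi,\dot V\varphi\rangle=\langle\varphi,\dot T\varphi\rangle .$$
If this were nonzero on $T_{s_0}\mathcal N$, then $\mathcal N\cap\{\Theta=0\}$ would contradict minimality. This proves the claim.

Finally, $\mathcal N$ is also minimal at all nearby points of $S_j$ that have the same minimal dimension. By the Lindelöf property, countably many $S'$ and $\mathcal N$ suffice. ∎

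**Lemma 5.** Let $(P,E)$ lie outside a certain thin set, with $E$ a regular value of $\Phi$. There are an open interval $I\ni E$, a constant $\theta_0>0$ and smooth vector fields $Z_a$ on $\mathbb M$ such that $A_a=A(Z_a)$ satisfies
$$1_I(H_a)\,i[H_a,A_a]\,1_I(H_a)\ge\theta_0\,1_I(H_a).$$
All iterated commutators of $H_a$ with $A_a$ are bounded.

*Proof.* For $a=0$ take $Z_0=\nabla\Phi\cdot\nabla$. Now fix a pair $\alpha$. For each $\mathcal N$ in Lemma 4, the set
$$\{(K,\mathcal E,v):(K,\mathcal E)\in\mathcal N,\ \ d\mathcal E=v\cdot dK\text{ on }T_{(K,\mathcal E)}\mathcal N\}$$
is an open part of the projectivized conormal bundle of $\mathcal N$. It is therefore empty or a $C^1$ manifold of dimension $d$. Its images under the maps
$$(K,\mathcal E,v)\mapsto\big(K+\kappa_i(v),\ \mathcal E+m(\kappa_i(v))\big)$$
form a thin set. Exclude all these sets.

For every $q_0$ there is then a neutral vector at $(P-q_0,E-m(q_0))$ with $\dot{\mathcal E}-\nabla m(q_0)\cdot\dot K=1$. Put $\xi=-\dot K$. The fibres $H_\alpha(q)=m(q)+H^{(2)}(P-q)$ satisfy
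$$\xi\cdot\nabla_qH_\alpha(q_0)=1+\dot T .$$
Let $Z=\xi\cdot\nabla_q+C\nabla_k\Phi\cdot\nabla_k$. By condition 1 and compactness, $Z\Phi\ge\frac12$ on $\{k:\Phi(q_0,k)=E\}$ when $C$ is large.

The commutator $i[H_\alpha,A(Z)]$ has fibres $B(q)=Z\Phi+\text{compact}$. By condition 2, and the virial theorem for the $k$-part of $Z$, we have $\langle\varphi,B(q_0)\varphi\rangle=\|\varphi\|^2$ on $\ker(H_\alpha(q_0)-E)$.

We claim that $B(q_0)+C'(H_\alpha(q_0)-E)^2\ge\frac14$ for large $C'$. Otherwise there are unit vectors $u_n$ with $(H_\alpha(q_0)-E)u_n\to0$ and $\langle u_n,Bu_n\rangle<\frac14$. A subsequence converges weakly to some $\varphi$ in the kernel. Compactness of $V$ gives $(\Phi-E)(u_n-\varphi)\to0$. Hence
$$\liminf\langle u_n,Bu_n\rangle\ge\|\varphi\|^2+\tfrac12(1-\|\varphi\|^2),$$
which is a contradiction.

By norm continuity, the claimed bound holds with $\frac15$ for $q$ near $q_0$. Glue finitely many such fields with a partition of unity in $q$. Functions of $q$ commute with $H_\alpha$, so the resulting field satisfies $i[H_\alpha,A_\alpha]+C'(H_\alpha-E)^2\ge\frac15$. This gives the Mourre estimate on a small interval.

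The $q$-component of $Z_\alpha$ depends only on $q$. Commutation with $A_\alpha$ therefore preserves the class of operators fibred over $q$ with smooth kernels. This proves the last assertion. ∎

### Choice of $P$

For almost every $P$, no $H_a(P)$ has an eigenvalue. To see this, write the expectation of $U_a(t)$ in a position basis vector as $\int e^{-itm(q)}G_t(P-q)\,dq$, where $|G_t|\le1$. By Plancherel's theorem, its $L^2(dP)$ norm is at most
$$C\sup_x\Big|\int e^{ixq-itm(q)}dq\Big|.$$
This tends to zero by stationary phase, because $\det\nabla^2m\ne0$ almost everywhere. Wiener's theorem now excludes atoms for almost every $P$.

Fix such a $P$, for which in addition the thin sets above contain only countably many $(P,E)$. The function $\Phi$ has finitely many critical values. By compactness of the shells, all but countably many energies lie in an open interval $I$ with these properties:

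* Lemma 5 holds on $I$.
* The shells in $\Phi^{-1}(\bar I)$ are regular, and the conclusion of Lemma 3 holds there with a common bound on $n$.

Call such intervals *good*. By Mourre's theorem, each $H_a$ is purely absolutely continuous.

## 5. Rescattering by a different pair is small

**Lemma 6.** Let $I$ be good and let $f\in C_c^\infty(I)$ be real. There is $\delta\in(0,1]$ such that, for $\alpha\ne\beta$, $a\in\{0,\alpha\}$, $r\ge1$ and $|\tau|\le c_0r$,
$$\|F_rD_\beta(\tau)f(H_a)u\|\le Cr^{-\delta}\|u\|_\alpha .$$

The proof adapts the $(T^*T)^N$ argument of Christ, Nagel, Stein and Wainger [CNSW].

*Proof.* By (4) we may take $a=0$. Let $\varphi$ be a unit vector with finite support in $X$, and put
$$w=f(H_0)D_\beta(-\tau)F_r\varphi .$$
We must estimate $\langle w,u\rangle$. The function $w$ is smooth and supported in $\Phi^{-1}(I)$. We have $\|w\|\le C$, and $\|w\|_\beta\le C_\eta r^\eta$ by (5).

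*Step 1: $w$ oscillates along the shells.* In $\beta$-coordinates put
$$\omega=|\nabla_k\Phi|^2,\qquad K_j=(\partial_{q_j}\Phi)\nabla_k\Phi\cdot\nabla_k,\qquad Y_j=\omega\partial_{q_j}-K_j .$$
Then $Y_j\Phi=0$, and
$$\omega^2\partial_{q_j}^2=(Y_j+K_j)^2-(\partial_{q_j}\omega)(Y_j+K_j),$$
$$\omega[K_j,Y_j]=(K_j\omega)(Y_j+K_j)+\omega^2[K_j,\partial_{q_j}].$$
Moving the $Y_j$ to the left, we obtain
$$\omega^3(1-\Delta_q)=\sum_j\sum_{l=0}^2Y_j^lC_{jl}.$$
Here the $C_{jl}$ are differential operators in $k$ alone, of order at most two, with smooth coefficients.

Write $V_\beta U_\beta(t)F_r\varphi=(1-\Delta_q)g_t$. For $|t|\le c_0r$, the decay of $V_\beta$ and Lemma 2 give
$$\|\langle y\rangle^2g_t\|\le C\|\langle X\rangle^{-2}U_\beta(t)F_r\varphi\|\le Cr^{-2}.$$
Insert this in Duhamel's formula for $D_\beta(-\tau)$. Since $\omega$ and $Y_j$ commute with functions of $H_0$, we get
$$\omega^3w=\sum_{j,l}Y_j^lw_{jl},\qquad\|w_{jl}\|\le Cr^{-1}.\tag{8}$$

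*Step 2: averaging.* For $0<\varepsilon\le1$, let $\zeta_\varepsilon$ be a standard even mollifier supported in $[-\varepsilon,\varepsilon]$. Define contractions
$$M_\alpha=\prod_{L\in\mathcal X_\alpha}\int\zeta_\varepsilon(s)e^{sL}ds,\qquad T=M_\alpha M_\beta,$$
with a fixed order in each product. Since $\|(e^{sL}-1)u\|\le|s|\|Lu\|$,
$$|\langle w,u\rangle|\le\|Tw\|\|u\|+C\varepsilon\|w\|_\beta\|u\|_\alpha .\tag{9}$$
By the spectral theorem, $\|Tw\|^{2N}\le C_N\|(T^*T)^Nw\|$. Furthermore,
$$(T^*T)^Nw(p)=\int_{\mathbb R^n}w(\Gamma(p,s))\,\zeta_\varepsilon^{\otimes n}(s)\,ds,\tag{10}$$
where $\Gamma$ is a composition of $n$ flows. It is analytic in $(p,s)$, and each $\Gamma(\cdot,s)$ preserves $\Phi$ and the measure.

Fix $N$ so large that the compositions from Lemma 3 can be obtained from $\Gamma$ by setting some times equal to zero. Define
$$\mathsf G=(\partial_s\Gamma)(\partial_s\Gamma)^{T}+\nabla\Phi(\Gamma)\nabla\Phi(\Gamma)^{T},\qquad \mathcal J=\omega(\Gamma)^3\det\mathsf G\ge0 .$$
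For $p\in\Phi^{-1}(\bar I)$, the matrix $\mathsf G$ is invertible exactly where $\Gamma(p,\cdot)$ is a submersion into the shell. By Lemma 3 and (∗), the analytic function $\mathcal J(p,\cdot)$ is not identically zero.

At every $(p,s)$, some directional $s$-derivative of $\mathcal J$ of finite order is therefore nonzero. In one variable, $|g^{(j)}|\ge1$ on an interval implies $|\{|g|\le\gamma\}|\le C_j\gamma^{1/j}$. Compactness and Fubini's theorem thus give $b>0$ such that
$$|\{s\in[-1,1]^n:\mathcal J(p,s)\le2\gamma\}|\le C\gamma^b\qquad(0<\gamma\le1),$$
uniformly for $p\in\Phi^{-1}(\bar I)$.

*Step 3: estimating (10).* Split the integral using a smooth function of $\mathcal J/\gamma$. One part is supported in $\{\mathcal J\le2\gamma\}$ and the other in $\{\mathcal J\ge\gamma\}$. By the Cauchy–Schwarz inequality and preservation of measure, the first part has $L^2$ norm at most $C(\varepsilon^{-n}\gamma^b)^{1/2}$.

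On the second part, both $\omega(\Gamma)^3$ and $\det\mathsf G$ are at least $c\gamma$. Because $Y_j$ is tangent to the shells, every smooth $g$ satisfies
$$(Y_jg)(\Gamma)=\big[(\partial_s\Gamma)^T\mathsf G^{-1}Y_j(\Gamma)\big]\cdot\nabla_s\,g(\Gamma).$$
Insert (8) and integrate by parts at most twice in $s$. The resulting coefficients are bounded by a fixed power of $(\varepsilon\gamma)^{-1}$. Hence
$$\|(T^*T)^Nw\|\le C(\varepsilon^{-n}\gamma^b)^{1/2}+C(\varepsilon\gamma)^{-C}r^{-1}.$$
Take $\varepsilon=\gamma^{b/(2n)}$ and $\gamma=r^{-b'}$ with $b'>0$ small. The right side is then bounded by a negative power of $r$. Finally, choose $\eta$ so small that $\varepsilon r^\eta$ is also a negative power of $r$. The lemma follows from (9). ∎

## 6. Proof of Theorem 2

Fix a good interval $I$ and a real $f\in C_c^\infty(I)$. Apply Lemma 6 to a cutoff equal to one on $\operatorname{supp}f$, and let $\delta$ be the resulting exponent. We treat positive times. Negative times follow by reversing the signs of the Hamiltonians and of the $A_a$.

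### 6.1 Escape under $H_a$

We use two elementary commutator bounds. If $g'$ is a Schwartz function, the Fourier representation of $g$ gives
$$\|[g(A/t),B]\|\le C_g\,t^{-1}\|[A,B]\|.$$
If $\chi\in C_c^\infty$ and $A$ is a first-order differential operator on $\mathbb M$ with smooth coefficients, Schur's test gives $\|[A,\chi(X/R)]\|\le C$ for $R\ge1$.

The minimal velocity theorem [HSS, Theorem 1.1] applies under the conclusions of Lemma 5. For $0<\vartheta<\theta_0$, uniformly in $b\in\mathbb R$, it gives
$$\|1(A_a\le b+\vartheta t)\,U_a(t)f(H_a)\,1(A_a\ge b)\|\le Ct^{-1}.$$
Put $\kappa=\theta_0/4$, $b=-\kappa t$ and $\vartheta=3\kappa$. We claim that, for small $c_1>0$,
$$\|(1-F_{c_1t})U_a(t)f(H_a)1(A_a\ge-\kappa t)\|\le Ct^{-1}.\tag{11}$$

Let $S$ be a smooth function of $X/(c_1t)$ that equals one for $|X|\le c_1t$ and vanishes for $|X|\ge2c_1t$. Let $\tilde S=1-F_{2c_1t}$ and $G=1(A_a>2\kappa t)$. Let $\tilde G$ be a smooth step function of $A_a/t$ that vanishes below $\kappa$ and equals one above $2\kappa$. The commutator bounds give
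$$SG=\tilde S\tilde G\,SG+O(t^{-1}).$$
Also $\|\tilde S\tilde G\|\le\|A_a\tilde S\|/(\kappa t)\le\frac12$ for small $c_1$ and large $t$. Thus $SG=O(t^{-1})$, and (11) follows.

### 6.2 Comparing the evolutions

**Lemma 7.** Let $c,\theta>0$, $R\ge1$ and $\|u\|\le C$. Write $u(t)=U_a(t)u$ and $r=R+t$. Suppose that, for all $t\ge0$, all $0\le\tau\le c_0cr$ and all pairs $\beta\ne a$,
$$\|(1-F_{2cr})u(t)\|+\|F_{cr}D_\beta(\tau)u(t)\|\le Cr^{-\theta}.\tag{12}$$
Then $U(-t)U_a(t)u$ converges as $t\to\infty$ and stays within $C'R^{-\theta}$ of $u$.

*Proof.* By (2) and the propagation bound in Lemma 2,
$$(U(\tau)-U_a(\tau))F_{2cr}=\sum_{\beta\ne a}F_{cr}D_\beta(\tau)F_{2cr}+O(r^{-\infty}).$$
Thus (12) gives $\|(U(\tau)-U_a(\tau))u(t)\|\le Cr^{-\theta}$. Sum over time steps in which $r$ increases by the factor $1+c_0c$. ∎

Take $u=f(H_a)u_0$ with $u_0$ finitely supported, and take $R=1$. The first term in (12) is controlled by (11). The second is controlled by Lemma 6 and (5), using any pair $\alpha\ne\beta$ when $a=0$. As $I$, $f$ and $u_0$ vary, these vectors span a dense subspace. Hence the $\mathcal W_a^\pm$ exist.

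Let $\mathcal R^\pm$ be the closed span of their ranges, with orthogonal projection $\mathcal P^\pm$. It reduces $H$ and lies in $\mathcal H_{\rm ac}(H)$.

### 6.3 Incoming and outgoing parts

Choose a real $\chi\in C_c^\infty$, supported in $\{1\le|X|\le4\}$, such that the functions $\chi_R=\chi(X/R)$ form a dyadic partition of unity on $\{X\neq0\}$.

**Lemma 8.** There are $c,\theta>0$ and uniformly bounded operators $Q_R^\pm$ for which the following hold up to norm errors $O(R^{-\theta})$:

1. $f(H)\chi_R=Q_R^++Q_R^-$ and $(Q_R^\pm)^*=Q_R^\pm$;
2. $(1-\mathcal P^\pm)Q_R^\pm=0$;
3. $(1-F_{2cR})U(\pm t)Q_R^\pm=0$, uniformly in $t\ge0$.

*Proof.* Put $\epsilon=\delta/4$ and $\rho=R^{2\epsilon}$. Let $g_+(s)=\pi^{-1/2}\int_{-\infty}^se^{-u^2}du$ and $g_-=1-g_+$. Using form sums, define
$$\Pi_\alpha=\Big(1+\rho^{-2}\sum_{L\in\mathcal X_\alpha}L^*L\Big)^{-1},\qquad\Pi_0=1-\sum_\alpha\Pi_\alpha,$$
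$$B_a^\pm=f(H_a)\,g_\pm(R^{\epsilon-1}A_a)\,\chi_R,\qquad Q_R^\pm=\sum_aB_a^\pm\Pi_a .$$

*Basic bounds.* We have $\|L\Pi_\alpha\|\le\rho$ for $L\in\mathcal X_\alpha$, and $1-\Pi_\alpha=\rho^{-2}\sum L^*L\Pi_\alpha$ as forms. For bounded $T$ it follows that
$$\|T(1-\Pi_\alpha)\|\le\rho^{-1}\sum_L\|LT^*\|,\qquad\|[\Pi_\alpha,T]\|\le2\rho^{-1}\sum_L\|[L,T]\|.\tag{13}$$
By Section 6.1, the three factors of $B_a^\pm$ commute up to $O(R^{\epsilon-1})$. Moreover, for $L\in\mathcal X_\alpha$ and $a\in\{0,\alpha\}$,
$$\|[L,B_a^\pm]\|\le CR^\epsilon,\qquad\|LB_a^\pm\|\le CR.\tag{14}$$

To prove (14), note that the commutators of $L$ with $f(H_a)$ and with $\chi_R$ are uniformly bounded. The operator $[L,A_a]$ has order one, and $e^{isA_a}$ has norm at most $Ce^{C|s|}$ on $\mathsf H^1$. So $[L,e^{isA_a}]:\mathsf H^1\to L^2$ has norm at most $C|s|e^{C|s|}$. Since the Fourier transform of $g_\pm'$ is Gaussian, $[L,g_\pm(R^{\epsilon-1}A_a)]:\mathsf H^1\to L^2$ has norm $O(R^{\epsilon-1})$. Finally, $\chi_R:L^2\to\mathsf H^1$ has norm $O(R)$. This gives the first bound. The second follows because $\|\chi_RL\|\le CR$.

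*Property 1.* By (3),
$$f(H)\chi_R-Q_R^+-Q_R^-=\sum_\alpha\big(f(H_\alpha)-f(H_0)\big)\chi_R(1-\Pi_\alpha)+O(R^{-\infty}).$$
By (5), $L(f(H_\alpha)-f(H_0))$ is bounded for $L\in\mathcal X_\alpha$. So the sum is $O(\rho^{-1})$ by (13). Also, (13) and (14) give $(Q_R^\pm)^*-Q_R^\pm=O(R^{-\epsilon})$.

*Properties 2 and 3.* We verify (12) for $u=B_a^+\Pi_a\varphi$ with $\|\varphi\|=1$, taking $\theta=\epsilon\delta/2$.

For $t\le c_0R$, use $(1-F_R)B_a^+=O(R^{\epsilon-1})$ and Lemma 2. For $t\ge c_0R$, use (11) and $g_+(-\kappa tR^{\epsilon-1})=O(t^{-\infty})$. For small $c$, these bound the first term of (12) by $Cr^{\epsilon-1}$.

For the second term, let $a\in\{0,\alpha\}$ and $\beta\ne\alpha$. By (5) and (14), $\|U_a(t)B_a^+\Pi_\alpha\varphi\|_\alpha\le Cr^{2\epsilon}$. Lemma 6 gives
$$\|F_{cr}D_\beta(\tau)U_a(t)B_a^+\Pi_\alpha\|\le Cr^{-2\epsilon}.$$
This settles $a=\alpha$. For $a=0$, write $\Pi_0=(1-\Pi_\beta)-\sum_{\alpha\ne\beta}\Pi_\alpha$. It remains to bound
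$$\|F_{cr}D_\beta(\tau)U_0(t)B_0^+(1-\Pi_\beta)\|.$$

* If $r\le R^{2/\delta}$, then (13), (14) and (5) with $\eta=\theta$ bound this by $C\rho^{-1}(R^\epsilon+r^\theta)\le CR^{-\epsilon}\le Cr^{-\theta}$.
* If $r\ge R^{2/\delta}$, then Lemma 6 with any $\alpha\ne\beta$, together with the second bound in (14), gives $Cr^{-\delta}R\le Cr^{-\delta/2}$.

Thus (12) holds. By Lemma 7,
$$U(t)Q_R^+=\sum_aU_a(t)B_a^+\Pi_a+O(R^{-\theta})$$
uniformly in $t\ge0$. This gives property 3. Multiplying by $U(-t)$ and letting $t\to\infty$ gives property 2. ∎

### 6.4 Completeness

Let $\psi\in\mathcal H_{\rm cont}(H)$ be orthogonal to $\mathcal R^+$, and let $\varphi$ be finitely supported. Write $\psi_t=U(t)\psi$ and $\varphi_t=U(t)\varphi$. By property 1,
$$\langle\psi_t,f(H)\chi_R\varphi_t\rangle=\langle\psi_t,Q_R^+\varphi_t\rangle+\langle U(-t)Q_R^-\psi_t,\varphi\rangle+O(R^{-\theta}).$$
For large $R$, properties 2 and 3 bound the two terms on the right by $CR^{-\theta}$, uniformly in $t\ge0$. Summing over dyadic $R\ge R_0$ gives
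$$\langle\psi,f(H)\varphi\rangle=\Big\langle\psi_t,f(H)\Big(1-\sum_{R\ge R_0}\chi_R\Big)\varphi_t\Big\rangle+O(R_0^{-\theta}).$$
The operator in parentheses has finite rank. By Wiener's theorem, the time average of the first term on the right tends to zero. Letting $R_0\to\infty$, we get $f(H)\psi=0$.

The spectral measure of $\psi$ is thus carried by the countable complement of the good intervals. It is also continuous, so $\psi=0$. Hence $\mathcal H_{\rm cont}(H)=\mathcal R^+$, and in the same way $\mathcal H_{\rm cont}(H)=\mathcal R^-$.

It remains to identify the channels. If $u\perp\mathcal B_\alpha$, apply Lemma 1 at $K=P-q$ and use dominated convergence in $q$. This gives $u'$ with $U_\alpha(t)u-U_0(t)u'\to0$. Therefore $\mathcal W_\alpha^+u\in\operatorname{Ran}\mathcal W_0^+$.

If $u\in\mathcal B_\alpha$, dominated convergence gives
$$\lim_{n\to\infty}\sup_t\|1(|y_\alpha|>n)U_\alpha(t)u\|=0 .$$
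On the other hand, $1(|y_\alpha|\le n)U_0(t)\to0$ strongly. For $\beta\ne\alpha$, the projection $1(|y_\alpha|\le n,\ |y_\beta|\le n')$ has finite rank. Since $H_\alpha$ is absolutely continuous, it follows that
$$1(|y_\beta|\le n')U_\alpha(t)u\to0\qquad(u\in\mathcal B_\alpha,\ \beta\ne\alpha).\tag{15}$$
These three facts show that the four channels are mutually orthogonal. Theorem 2 is proved. ∎

## 7. Proof of Theorem 1

### 7.1 Dressing the bands

Assume (S$_N$). For small $\|\phi\|$, consider $H_\Lambda(s)=\sum h_x+s\sum\phi_x$. Its bands near $E_\Lambda(s)+n\mu$, $0\le n\le N$, are separated from the rest of the spectrum by more than some $\gamma>0$, uniformly in $\Lambda$ and $s\in[0,1]$.

We use the quasi-adiabatic flow of Hastings and Wen in the form established in [BMNS] and [NSY, §§5–7]. The latter allows unbounded $h$. Take the weight $w$ used there. It is even, decays faster than every power, has integral one, and has Fourier transform supported in $[-\gamma,\gamma]$. With $\tau^s_t$ the dynamics of $H_\Lambda(s)$, put
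$$\mathcal I_s(B)=\int w(t)\tau_t^s(B)\,dt,\qquad\mathcal K(s)=\int w(t)\int_0^t\tau_u^s\Big(\sum_x\phi_x\Big)du\,dt .$$
Let $\mathcal U'=i\mathcal K\mathcal U$ with $\mathcal U(0)=1$.

Call an operator *almost local at $x$* if operators supported within distance $r$ of $x$ approximate it to $O(r^{-\infty})$. The cited results are these.

* $\mathcal U(s)$ maps each of the isolated bands of $H_\Lambda(0)$ onto the corresponding band of $H_\Lambda(s)$.
* The map $\mathcal I_s$ and conjugation by $\mathcal U(s)^{\pm1}$ preserve almost locality. The bounds are uniform in $\Lambda$, $s$ and $\|\phi\|\le1$.
* As $\Lambda\nearrow\mathbb Z^d$, these maps converge in norm on local operators, uniformly in $s$, to translation covariant maps. The limit of $B\mapsto\mathcal U(1)^*B\,\mathcal U(1)$ is an automorphism $\mathfrak a$ of the quasi-local algebra.

Since $i[H_\Lambda(s),\mathcal K(s)]=\sum_x(\mathcal I_s(\phi_x)-\phi_x)$, differentiation in $s$ gives
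$$\mathcal U(1)^*(H_\Lambda-E_\Lambda)\,\mathcal U(1)=\sum_xh_x+\sum_x\tilde\phi_x,\qquad\tilde\phi_x=\int_0^1\mathcal U(s)^*\mathcal I_s(\phi_x)\,\mathcal U(s)\,ds-\text{const}.\tag{16}$$
By the Fourier support of $w$, each $\tilde\phi_x$ preserves the unperturbed bands with $n\le N$. We choose the constants so that each $\tilde\phi_x$ annihilates the product vacuum. They then sum to $E_\Lambda$. The $\tilde\phi_x$ have almost local infinite-volume limits, which we denote by the same symbols.

The limiting ground state is the product state composed with $\mathfrak a$. We may therefore realize its GNS representation on the infinite tensor product space, with $\Omega$ the product vacuum. There $\mathbf H$ is the weak, hence strong, resolvent limit of (16). The band projections converge strongly, so $\mathcal H_n$ is the eigenspace of $\sum h_x$ for the eigenvalue $n\mu$.

Let $w_j$ be a unit eigenvector of $h$ for $j\mu$, and put
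$$a^*=\sum_{j=1}^\ell\sqrt j\,|w_j\rangle\langle w_{j-1}| .$$
Then $J_n$ is a partial isometry onto $\mathcal H_n$. Its initial projection $\mathsf P_n$ projects onto the symmetric functions that vanish whenever more than $\ell$ arguments coincide.

These operators give the same scattering states as [Y]. Indeed, the creation operators $B$ used there are almost local and satisfy $B\Omega\in\mathcal H_1$. So $B\Omega=\sum c_ya_y^*\Omega$ with $c$ rapidly decreasing, and $B-\sum c_ya_y^*$ is almost local and annihilates $\Omega$. In a product of wave packets with disjoint velocity supports, this difference can be commuted to the right at a cost $O(|t|^{-\infty})$.

### 7.2 Exact reduction to the form (1)

For $\mathbf x=(x_1,\dots,x_j)$ with $j\le N$, put
$$C_{\mathbf x}=\sum_z[\cdots[\tilde\phi_z,a^*_{x_1}],\dots,a^*_{x_j}].$$
This operator is uniformly almost local at $x_1$, and its norm decays rapidly in the diameter of $\mathbf x$. Also $C_{\mathbf x}\Omega\in\mathcal H_j$. Thus
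$$\tilde V_j\delta_{\mathbf x}=(j!)^{-1/2}J_j^*C_{\mathbf x}\Omega$$
defines a short-range operator. Commuting $\tilde\phi_z$ through the creation operators gives
$$\mathbf HJ_n=J_n\Big(n\mu+\sum_{\emptyset\ne I\subset\{1,\dots,n\}}(\tilde V_{|I|})_I\Big),\tag{17}$$
where the subscript $I$ indicates the variables acted on. In particular, $m(p)=\mu+\tilde V_1$.

The $\tilde V_j$ need not be self-adjoint, but this can be repaired. Suppose $\mathbf HJ_n=J_n(\tilde H+\tilde V)$, with $\tilde H$ self-adjoint and permutation invariant and $\tilde V$ short-range. Write $\mathsf P=\mathsf P_n$. Then $\mathsf P\tilde H\mathsf P^\perp=-\mathsf P\tilde V\mathsf P^\perp$, so
$$H^{(n)}:=J_n^*\mathbf HJ_n+\mathsf P^\perp\tilde H\mathsf P^\perp=\tilde H+\mathsf P\tilde V+\mathsf P^\perp\tilde V^*\mathsf P .$$
This operator is self-adjoint and differs from $\tilde H$ by a short-range operator. It commutes with permutations and with $\mathsf P$, and it satisfies $\mathbf HJ_n=J_nH^{(n)}$.

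For $n=2$ we obtain $H^{(2)}=m(p_1)+m(p_2)+V$, with $\mathsf P_2V=\mathsf P_2\tilde V_2$. Since $J_3=J_3(\mathsf P_2)_\alpha$, we may replace $\tilde V_2$ by $V$ in (17) for $n=3$. Applying the construction again gives an operator $H=H^{(3)}$ of the form (1), with $\mathbf HJ_3=J_3H$.

### 7.3 Parts (a) and (b)

The map $J_n$ identifies $\mathbf H|_{\mathcal H_n}$ with the restriction of $H^{(n)}$ to the reducing subspace $\operatorname{Ran}\mathsf P_n$. This identification respects total momentum. Under the free evolution, the probability that two particles coincide tends to zero. So $W_n^\pm$ is isometric on symmetric functions, and (a) follows by applying $J_2$ to Lemma 1.

For (b), integrate Theorem 2 over $P$ and apply $J_3$. The free channel gives $\operatorname{Ran}W_3^\pm$. By permutation symmetry and $J_3=J_3(\mathsf P_2\otimes1)$, each of the other three channels gives the range of
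$$W_{21}^\pm=\sqrt3\,J_3\mathcal W_{12}^\pm(J_2^*\otimes J_1^*).$$
Let $u=(\mathsf P_2\otimes1)u\in\mathcal B_{12}$. By (15), $\mathsf P_3\mathcal W_{12}^\pm u$ is the symmetrization of $\mathcal W_{12}^\pm u$. It is therefore the average of three orthogonal vectors of norm $\|u\|$, one in each bound-pair channel. Hence $W_{21}^\pm$ is isometric, and its range is orthogonal to $\operatorname{Ran}W_3^\pm$. This proves (b).

In both bands the incoming and outgoing scattering subspaces equal $\mathcal H_n\ominus\mathcal B_n$. The scattering operator is therefore unitary.

### 7.4 Part (c)

For the perturbation $\lambda\phi$, the operators $\lambda^{-1}\tilde\phi_z$ are almost local uniformly in $\lambda$. By (16) and Duhamel's formula, they converge in norm to $\mathcal I_0(\phi_z)-\langle\Omega,\phi_z\Omega\rangle$ as $\lambda\to0$. Hence $(m-\mu)/\lambda$ converges in $C^\infty$ to the first-order term $m_1$. Its hopping amplitudes are
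$$\sum_z\big\langle a_x^*\Omega,\,(\phi_z-\langle\Omega,\phi_z\Omega\rangle)\,a_0^*\Omega\big\rangle .$$

For an analytic function $g$, let $\mathfrak i_p$ be the ideal generated by the components of $\nabla g-\nabla g(p)$ in the ring $\mathcal O_p$ of analytic germs at $p$. Let $\mathfrak m_p$ be the maximal ideal, and put $n=2^d$. Consider the condition
$$\dim\mathcal O_p/(\mathfrak i_p+\mathfrak m_p^{n+1})\le n\quad\text{for all }p .$$
It is a lower bound on the rank of a matrix formed from finitely many derivatives of $g$. By compactness of $\mathbb T^d$, it is open in $C^\infty$. It holds for $m_1$, because each function $\sin p_j-\text{const}$ vanishes to order at most two. So it holds for $(m-\mu)/\lambda$ when $\lambda\ne0$ is small.

The condition forces $\mathfrak i_p+\mathfrak m_p^j=\mathfrak i_p+\mathfrak m_p^{j+1}$ for some $j\le n$. Nakayama's lemma then gives $\mathfrak m_p^j\subset\mathfrak i_p$. Every point is thus isolated in its fibre of $\nabla m$, and by compactness the fibres are finite. ∎
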